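\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\rk}{rk}
\title{The least ramification needed to lift an automorphism of a K3 surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For every automorphism of finite order of a K3 surface over an algebraically closed field of characteristic $p>0$, we determine the least degree of an extension of the ring of Witt vectors $W$ over which it lifts. There is no restriction on $p$ or on the order. An automorphism of order $n$ always lifts over $W[\zeta_{2n}]$, and it lifts over $W[\zeta_n]$ apart from an explicit non-empty class in characteristic $2$. We also characterize the automorphisms of arbitrary order which lift over $W$. For every odd $p$ we construct an automorphism of zero entropy which has no lifting to characteristic $0$.
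\end{abstract}

\section{Introduction}

Suppose an automorphism of a projective K3 surface in characteristic $0$ multiplies the $2$-form by $\zeta$. Then $\zeta$ is a root of unity, of order $d$ say, and the minimal polynomial of the automorphism on the transcendental lattice is the cyclotomic polynomial $\Phi_d$ (\cite{Ni1}). Every field of definition contains $\zeta$. After reduction modulo $p$, the $2$-form no longer sees the $p$-part of $d$. To decide over which rings an automorphism in characteristic $p$ can be lifted, one has to recover this $p$-part in another way.

Let $k$ be an algebraically closed field of characteristic $p>0$. We put $W=W(k)$ and $K=W[1/p]$. The letter $O$ always denotes the ring of integers of a finite extension of $K$, and its \emph{degree} is $[O:W]$. We write $\zeta_n$ for a primitive $n$-th root of unity. The degree of $W[\zeta_n]$ is the value of the Euler function $\phi$ on the $p$-part of $n$. An automorphism $\alpha$ of a K3 surface $X/k$ is \emph{liftable over $O$} if $(X,\alpha)$ is the special fiber of a smooth projective $O$-scheme with an $O$-automorphism.

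We put $N=NS(X)$ and $H=H^2_{cris}(X/W)$. The eigenvalue of $\alpha$ on $H^0(X,\Omega^2_X)$ is denoted by $\rho(\alpha)$, and $\alpha$ is symplectic if $\rho(\alpha)=1$. For a lattice $L$ we put $A_L=L^\vee/L$ and $\disc L=|A_L|$. For an isometry $g$, the invariant lattice is $L^g$ and its orthogonal complement is $L_g$. When $X$ has finite height, $T_{cris}(X)$ is the orthogonal complement of $N$ in $H$. When $X$ is supersingular, $N$ has rank $22$ (\cite{MP1}, \cite{KMP}, \cite{IIK}) and $A_N\simeq(\Z/p)^{2\sigma}$, where $\sigma$ is the Artin invariant.

Jang (\cite{J1}, Theorem 3.3) proved that, for odd $p$, an automorphism $\alpha$ is liftable over $W$ in two situations. In the first, $X$ has finite height and $\alpha$ is weakly tame, that is, its order on $T_{cris}(X)$ is prime to $p$. In the second, $X$ is supersingular, $\alpha$ has finite order prime to $p$, and either $\rho(\alpha)\ne1$ or $\sigma\ge2$. For surfaces of finite height over $\overline{\F}_p$, Ito, Ito and Koshikawa (\cite{IIK}) lifted cohomological actions of tori over a finite extension of $W$. On the negative side, supersingular K3 surfaces can have non-cyclic finite groups of automorphisms which do not lift (\cite{DK}, \cite{OS}), and automorphisms of positive entropy which do not lift (\cite{EO}, \cite{EOY}, \cite{Sc}, \cite{Sh}).

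Our first two results replace Jang's sufficient conditions by necessary and sufficient ones, for all $p$ and all automorphisms.

\medskip
\noindent\textbf{Theorem 3.1.} Let $X$ be of finite height and let $d$ be the order of $\alpha\in\Aut(X)$ on $T_{cris}(X)$. Then $d$ is finite, and $\alpha$ is liftable over $O$ if and only if $\zeta_d\in O$.

\medskip
\noindent\textbf{Theorem 3.4.} Let $X$ be supersingular. Then $\alpha\in\Aut(X)$ is liftable over $W$ if and only if there is a primitive $\alpha$-stable sublattice $T\subset N$, orthogonal to an ample class, such that $\disc T>\disc T^\perp$ and $\Phi_d(\alpha)T=0$ for some $d$ with $\zeta_d\in W$.

\medskip
Now let $\alpha$ be of finite order $n$. Let $n'$ be the prime-to-$p$ part of $n$ and put $\alpha_p=\alpha^{n'}$. We attach to $\alpha$ a power $q\ge1$ of $p$ which divides $n$. If $X$ has finite height, $q$ is the $p$-part of the order of $\alpha$ on $T_{cris}(X)$. If $X$ is supersingular, $q$ is the least power of $p$ such that
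$$\disc N_g<\disc N^g\qquad\text{for }g=\alpha_p^{\,q}.$$
We call $\alpha$ \emph{exceptional} if $X$ is supersingular and the following hold.
\begin{enumerate}
\item[(E1)] $q=p$, $\ \rho(\alpha)=\pm1$ and $\disc N_{\alpha_p}=\disc N^{\alpha_p}$.
\item[(E2)] If $p$ is odd, the form on the lattice $\ker(\alpha-\rho(\alpha))\subset N$ is not divisible by $p$, and when $\rho(\alpha)=1$ this lattice has rank at least $\sigma+2$.
\end{enumerate}
The main result of the paper is the following.

\medskip
\noindent\textbf{Theorem 4.6.} Let $\alpha$ be an automorphism of finite order $n$ of a K3 surface $X/k$.
\begin{enumerate}
\item The least degree of a ring over which $\alpha$ is liftable is $\phi(q)$ if $\alpha$ is not exceptional, and $2$ if $\alpha$ is exceptional.
\item $\alpha$ is liftable over $W[\zeta_q]$, unless $p=2$ and $\alpha$ is exceptional. In that case it is liftable over $W[\zeta_4]$ if $n\neq8$, and over $W[\zeta_8]$ if $n=8$.
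\item If $X$ has finite height or $q\notin\{p,4\}$, then $\alpha$ is liftable over $O$ if and only if $\zeta_q\in O$.
\end{enumerate}

\noindent\textbf{Corollary 4.7.} An automorphism of order $n$ is liftable over $W[\zeta_{2n}]$. It fails to be liftable over $W[\zeta_n]$ exactly when $p=2$, $n\equiv2\pmod 4$ and it is exceptional. If $p\nmid n$, it is liftable over $W$.

\medskip
For curves, cyclic actions lift to characteristic $0$ by \cite{OW} and \cite{Po}, and the strong form of Oort's conjecture predicts that $W[\zeta_n]$ suffices. Corollary 4.7 settles the corresponding question for K3 surfaces. The exception in characteristic $2$ does occur (Example 5.1). Finite order cannot be weakened to zero entropy, which means that all eigenvalues on $N$ are roots of unity.

\medskip
\noindent\textbf{Theorem 5.2.} For every odd $p$, some supersingular K3 surface over $k$ has an automorphism of zero entropy which is not liftable over any $O$.

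\medskip
Like Jang, we lift the Hodge line to an eigenline. For a wild automorphism there is no integral eigenspace decomposition. We therefore lift, together with $\alpha$, a lattice of line bundles whose complement in $H$ is a module over $\Z[\zeta_d]$. On a supersingular surface this is possible under an inequality of discriminants. When the inequality fails, a power of $\alpha$ falls under Nikulin's classification of complex symplectic automorphisms, and we can pass from $d$ to $d/p$.

\section{Deformation over a ramified base}

We use the deformation theory of \cite{De1}, \cite{De2} and \cite{Og1}. Let $R=W[[t_1,\dots,t_{20}]]$ be the universal deformation ring of $X$, and let $(\cH,\nabla)$ be the second de Rham cohomology of the universal family. The Hodge filtration is written $F^2\subset F^1$, and $H_k=H^2_{dR}(X/k)$. The locus to which a non-trivial line bundle extends is a divisor which is flat over $W$.

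\begin{lem}
We have $(x,x)\in2R$ for all $x\in\cH$.
\end{lem}
\begin{proof}
Let $p=2$. For an algebraic K3 surface $Y$ over an algebraically closed field of characteristic $2$, the pairing on $H^2_{dR}(Y)$ is alternating (cf.\ \cite{Og2}). To see this, lift $Y$ to the ring of integers of a complete algebraically closed field $C$ of characteristic $0$. By \cite{BMS}, the second $A_{\inf}$-cohomology modulo $2$ embeds in $H^2_{\acute et}(Y_C,\F_2)\otimes C^\flat$ and surjects onto $H^2_{dR}(Y)$, compatibly with products. The assertion follows because the K3 lattice is even.

Let $h\in R/2$ be the Hasse invariant. The locus in $\operatorname{Spec}R/2$ to which an ample bundle extends has dimension $19$. Its supersingular locus is cut out by $h$ and nine more equations (\cite{Ar}) and has dimension at most $9$ (\cite{Og3}, Theorem 15). So some algebraic fiber is ordinary.

The map $x\mapsto(x,x)$ is additive modulo $2$. Let $\mathfrak a$ be the ideal of $(R/2)[1/h]$ generated by its values. We have just seen that $\mathfrak a$ is a proper ideal. Over this ring $\cH=F^1\oplus C_0=F^2\oplus C_1$, where $C_\bullet$ is the conjugate filtration, and $F^2$ and $C_0$ are isotropic. Hence $\mathfrak a$ is generated by the values on $F^1/F^2$, and also by the values on $C_1/C_0$. The Cartier isomorphism identifies the second quotient with the Frobenius pull-back of the first, compatibly with products. Therefore $\mathfrak a\subset\mathfrak a^2$, and $\mathfrak a=0$.
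\end{proof}

We put $Q(x)=(x,x)/2$ on $\cH$ and on every even lattice. By pull-back, $Q$ is defined on $H^2_{dR}$ of any deformation of $X$. It vanishes on $F^2$, it is preserved by isomorphisms, and $dQ(x)=(x,\nabla x)$. Also $Q(c_1(L))=L^2/2$. Each of these identities can be checked on a universal base which is flat over $W$.

Let $B\to A$ be a surjection of artin local $W$-algebras with residue field $k$, whose kernel $I$ has square zero. We give $I$ the \emph{trivial} divided powers, which vanish in degrees $\geq 2$. For a deformation $X_A$ we put $H_B=H^2_{cris}(X_A/B)$. This is $H^2_{dR}(X_B/B)$ for any lifting $X_B$. If the coordinates of two liftings differ by $u_i\in I$, the two identifications differ by $1+\sum u_i\nabla_{\partial/\partial t_i}$. So $Q$ is well defined on $H_B$ and is invariant under $\Aut(X_A/A)$.

\begin{lem}[cf.\ \cite{De2} and \cite{Og1}, Proposition 1.12]
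The liftings of $X_A$ over $B$ correspond bijectively to the rank one direct summands of $H_B$ which lift $F^2$ and on which $Q=0$. An automorphism of $X_A$ extends if and only if it preserves this line. A line bundle extends if and only if its crystalline Chern class is orthogonal to this line.
\end{lem}
\begin{proof}
The two sets are torsors under $H^1(X,T_X)\otimes I$ and $\operatorname{Hom}(F^2,F^1/F^2)\otimes I$, formed over $A$. By the formula above, the map between them is equivariant for the Kodaira--Spencer isomorphism. The second assertion follows by functoriality. The obstruction to extending a line bundle is the image of its Chern class in $H_B/F^1$.
\end{proof}

For $p=2$ the trivial divided powers $\delta$ on $2W_2$, where $W_2=W/4$, differ from the usual ones $\gamma$. The next lemma deals with this. It is an elementary counterpart of a comparison theorem of Li and Liu (\cite{LL}).

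\begin{lem}
Let $p=2$. There is an $\Aut(X)$-equivariant isomorphism $H^2_{cris}(X/(W_2,\delta))\simeq H/4H$ which preserves the pairing, and preserves Chern classes up to a unit.
\end{lem}
\begin{proof}
For a smooth $k$-algebra $C$, let $P$ be the polynomial ring over $W_2$ on the set $C$, with the Frobenius lift $F$ which squares the variables. The divided power envelopes of $P^{\otimes(\bullet+1)}\to C$ relative to $\gamma$ and to $\delta$ are cosimplicial rings $D_\gamma$ and $D_\delta$. They are functorial in $C$ and compute the two crystalline cohomologies.

The map $F$ extends to $D_\gamma$. It satisfies $F(a)\equiv a^2\pmod 2$, and it sends the divided power ideal $J$ into $2D_\gamma$. Since $4=0$, the map $\gamma'=\gamma_2+F$ on $J$ satisfies
$$2\gamma'(x)=x^2,\qquad\gamma'(ax)=a^2\gamma'(x),\qquad\gamma'(x+y)=\gamma'(x)+xy+\gamma'(y).$$
So it is the second divided power of a unique divided power structure (\cite{St}, Tag 07GS). As $\gamma'(2)=0$, this structure extends $\delta$. We obtain a functorial map $D_\delta\to D_\gamma$ which is the identity modulo $2$. It induces a natural multiplicative map $\tau$ between the two cohomologies of smooth $k$-schemes. For $X$ both are free over $W_2$, so $\tau$ is bijective.

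On projective spaces $\tau$ multiplies the hyperplane class by a fixed $u\in1+2W_2$. Hence it multiplies all first Chern classes on smooth projective varieties by $u$. Blowing up a point of $X$ does not change $H^4$, and the square of the exceptional class has trace $-1$. Since $u^2=1$, the map $\tau$ preserves the trace, and so the pairing.
\end{proof}

In the rest of this section, $\alpha\in\Aut(X)$ and $S\subset N$ is an $\alpha$-stable sublattice. We assume that $S$ contains an ample class and that $S\otimes k\to H_k$ is injective. Let $E\subset H$ be the orthogonal complement of $S$. Then $E_k=(S\otimes k)^\perp$ contains $F^2$. If $S$ extends to $X_A$, its orthogonal complement $E_B\subset H_B$ is a direct summand whose formation commutes with base change.

\begin{lem}
Let $\pi$ be a uniformizer of $O$, $A=O/\pi^m$ and $B=O/\pi^{m+1}$. Assume that $\alpha$ and $S$ extend to $X_A$, and let $P\in O[x]$. If one of the identities
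$$P(\alpha)y=0,\qquad (y,P(\alpha)y)=0$$
holds for all $y\in E\otimes O$, then it holds for all $y\in E_B$.
\end{lem}
\begin{proof}
Let $e$ be the degree of $O$ and $r=\min(m,e)$, so that $A/p=k[t]/t^r$. Let $D\subset K[[t]]$ be the $p$-adically completed divided power envelope of $W[t]\to A/p$. On $H^2_{cris}(X_{A/p}/D)$ the action of $\alpha$, the pairing and the classes of $S$ are horizontal. A horizontal tensor over $K[[t]]$ which vanishes at $t=0$ is zero. So the identity holds on $E_D\otimes_WO$.

If $m<e$, then $B=k[t]/t^{m+1}$, and we conclude by base change along $D\to B$. If $m\ge e$, we use the divided power morphism $D\to(B,pB)$. The usual divided powers are trivial on $\pi^mB$ when $m>e/(p-1)$. So only the case $p=2$, $m=e$ is left.

In this case put $B'=W[t]/(4,2t,t^{e+1})$, with trivial divided powers on $(2,t^e)$. It maps onto $B$, and it embeds in $W_2\times k[t]/t^{e+1}$. After tensoring with $O$, the identity holds over the first factor by Lemma 2.3, and over the second by base change from $D$. Hence it holds on $E_{B'}\otimes_WO$, and so on $E_B$.
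\end{proof}

\begin{prop}
Assume $\Phi_d(\alpha)E=0$.
\begin{enumerate}
\item If $d\ge3$, then $(X,\alpha,S)$ lifts over $W[\zeta_d]$.
\item Let $d\le2$. Assume that the quadric $Q=0$ in $\mathbb P(E)$ is a regular divisor at the point $F^2$, and that it has an $O$-point specializing to $F^2$. Then $(X,\alpha,S)$ lifts over $O$. This applies with $O=W$ if $F^2\not\subset S\otimes k$.
\end{enumerate}
\end{prop}
\begin{proof}
Since $S$ contains an ample class, it is enough to find a formal lifting.

(1) Put $O=W[\zeta_d]$. Choose a root $\zeta$ of $\Phi_d$ lifting $\rho(\alpha)$, and write $\Phi_d=(x-\zeta)\Psi$ with $\Psi=\sum\psi_ix^i$. Suppose that we have a lifting over $A=O/\pi^m$ on which $\alpha$ multiplies a generator $\omega_A$ of $F^2$ by $\zeta$. Put $B=O/\pi^{m+1}$.

The ring $W[x]/\Phi_d$ is a product of discrete valuation rings, so $E$ is projective over it. By Lemma 2.4, $E_B$ is a $B[x]/\Phi_d$-module. It is flat over $B$ with projective fiber $E_k$, hence projective. The kernel of $x-\zeta$ on $A[x]/\Phi_d$ is generated by $\Psi$. Therefore $\omega_A$ lifts to an eigenvector $\omega_B=\Psi(\alpha)y$ with $y\in E_B$.

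We claim that $Q(\omega_B)=0$. We have $Q(\omega_B)=\zeta^2Q(\omega_B)$, so we may assume that $\zeta^2-1$ is not a unit. Then
$$Q(\Psi(\alpha)y)=(y,P(\alpha)y),\qquad P=\tfrac12\sum_i\psi_i^2+\sum_{i<j}\psi_i\psi_jx^{j-i}.$$
This also makes sense for $p=2$, since then $d\geq4$ is a power of $2$ and $\sum\psi_i^2=\sum_{i<d/2}\zeta^{2i}=0$. The expression vanishes on $E\otimes O$ because $\zeta^2\ne1$. Lemma 2.4 gives the claim. By Lemma 2.2, $\omega_B$ defines the required lifting over $B$.

(2) We show that the quadric is a local model, as for orthogonal Shimura varieties (\cite{MP2}). Let $r=\rk S$ and let $(R_S,\mathfrak m)$ be the deformation ring of $(X,S)$. It is defined in $R$ by $r$ equations, so $\dim R_S\ge21-r$.

Over $R_S/(p,\mathfrak m^2)$, crystalline cohomology gives an isometry between $\cH$ and the constant module $H$ which respects the classes of $S$. It extends over $R_S$ with the same property. Indeed, along a small extension it lifts to an isometry, because the orthogonal group of $Q$ is smooth. The error on $S$ is a map $\eta:S\otimes k\to H_k$ with $(s,\eta s)=0$. It extends to an endomorphism $\eta$ of $H_k$ with $(x,\eta x)=0$, by which we can correct the isometry.

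The image of the Hodge line now defines a map from the completed local ring of the quadric to $R_S$. It is surjective by Lemma 2.2 for $k[\epsilon]\to k$. Its source is a domain of dimension $21-r$, so it is an isomorphism. Thus $(X,S)$ lifts over $O$. If $\alpha$ extends over $O/\pi^m$, then $\alpha=\pm1$ on $E_B$ by Lemma 2.4, so it extends over $O/\pi^{m+1}$ by Lemma 2.2.

Finally, if $F^2\not\subset S\otimes k=E_k^\perp$, the quadric is smooth over $W$ at $F^2$.
\end{proof}

\section{Automorphisms of arbitrary order}

Let $\varphi$ be the crystalline Frobenius divided by $p$. It is a semilinear isometry of $H\otimes K$. The map $N/pN\to H_k$ is injective (\cite{De1}, \cite{Og1}), so $N\otimes\Z_p$ is a direct summand of $H^{\varphi=1}$.

\begin{thm}
Let $X$ be of finite height and let $d$ be the order of $\alpha\in\Aut(X)$ on $T_{cris}(X)$. Then $d$ is finite, and $\alpha$ is liftable over $O$ if and only if $\zeta_d\in O$.
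\end{thm}
\begin{proof}
Write $H=H_{<0}\oplus H_{=0}\oplus H_{>0}$ according to the slopes of $\varphi$. Then $N\otimes W$ is a direct summand of $H_{=0}$ and $F^2\subset H_{>0}\otimes k$. So $N\otimes k\to H_k/F^2$ is injective. By Proposition 2.5 for the identity, $(X,N)$ lifts over $W$.

The finiteness of $d$ follows as in \cite{LM} and \cite{J2}. A power of $\alpha$ is trivial on $A_N$. By the Torelli theorem it agrees on $N$ with a symplectic automorphism $\beta$ of the geometric generic fiber. Since $\beta$ preserves the relatively ample classes, it specializes to $X$, by the theorem of Matsusaka and Mumford. The specialization is trivial on $T_{cris}(X)$. It differs from our power of $\alpha$ by an automorphism which fixes an ample class, and which therefore has finite order.

The isocrystal $H_{<0}\otimes K$ is simple. Hence some $\Phi_c(\alpha)$ kills $H_{<0}$ and its dual $H_{>0}$. We claim that it kills $T_{cris}(X)$. Let $\varepsilon\in\Q[\alpha]$ be the projector whose kernel is the generalized kernel of $\Phi_c(\alpha)$. Its image has slope $0$. Spread $(X,\alpha)$ out over a smooth variety $U$ over a finite field, small enough that this remains true at all points.

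At a closed point, the characteristic polynomial of Frobenius on $\varepsilon H^2(\Q_\ell(1))$ is rational and equals its crystalline counterpart (\cite{KM}). Its roots have absolute value $1$ at all places. So they are roots of unity of degree at most $22$. Frobenius is semisimple on $H^2$ of a K3 surface (\cite{De3}). By the Chebotarev theorem, $\pi_1(U)$ acts on $\varepsilon H^2(\Q_\ell(1))$ through a linear group of finite exponent, which is finite. By the Tate conjecture for K3 surfaces over finitely generated fields (\cite{MP1}, \cite{KMP}, \cite{IIK}), this space lies in $N\otimes\Q_\ell$. Comparing ranks, $\varepsilon$ kills $T_{cris}(X)$. This proves the claim, and $c=d$.

By Proposition 2.5 with $S=N$, $\alpha$ is liftable over $W[\zeta_d]$. Conversely, take a lifting over $O$, and let $\zeta\in O$ be the eigenvalue on its $2$-form. The transcendental $\ell$-adic cohomology of the generic fiber contains that of $X$. So $\zeta$ has order $d$.
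\end{proof}

From now on $X$ is supersingular unless stated otherwise. We put $M=N^\vee$. For a primitive non-degenerate sublattice $L\subset N$ we put
$$V(L)=(M\cap L_\Q)/L\subset A_N,\qquad v(L)=\dim_{\F_p}V(L),\qquad l(L)=\dim_{\F_p}A_L/pA_L.$$
The orthogonal projection $M\to L^\vee$ is surjective. For $p=2$, we call $L$ \emph{coeven} if $(x,x)\in\Z$ whenever $x\in L^\vee$ and $2x\in L$. Equivalently, $Q$ vanishes on the radical of $L/2L$.

The next lemma rests on Ogus' description of $H$ (\cite{Og1}). Part (3) goes back to Nygaard (\cite{Ny}, see also \cite{OS}), and the first assertion of (4) to Rudakov and Shafarevich (\cite{RS}).

\begin{lem}
Let $L$ be as above.
\begin{enumerate}
\item We have $v(L)+v(L^\perp)=2\sigma$ and $pA_L\simeq pA_{L^\perp}$. Moreover
$$\log_p(\disc L/\disc L^\perp)=l(L)-l(L^\perp)=2(v(L)-\sigma).$$
\item The map $L\otimes k\to H_k$ is injective if and only if $v(L)\le\sigma$. The map $L\otimes k\to H_k/F^2$ is injective if and only if $v(L)<\sigma$.
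\item If $f\in\Z[x]$ and $f(\rho(\alpha))=0$, then $f(\alpha)M\subset N$.
\item If $p=2$, then $(x,x)\in\Z$ for all $x\in M$, and $L$ is coeven if and only if $L^\perp$ is.
\item Put $E=H\cap L_K$. If $F^2\subset E_k$, then $v(L)\ge\sigma$. If $v(L)=\sigma$, then $E=L_W$, the line $F^2$ lies in the radical of $E_k$, and $Q(\omega)\in pW^\times$ for every $\omega\in E$ lifting a generator of $F^2$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Put $\Gamma=N/(L\oplus L^\perp)$. The projection of $N$ to $L_\Q$ is dual to $M\cap L_\Q$. Hence $\disc L=|\Gamma|p^{v(L)}$, and likewise for $L^\perp$. Also $\disc L\cdot\disc L^\perp=|\Gamma|^2p^{2\sigma}$. The group $\Gamma$ injects into $A_L$ and into $A_{L^\perp}$, and the image of $pM$ in $\Gamma$ maps onto $pA_L$ and onto $pA_{L^\perp}$. The assertions follow.

(2) Put $H_i=H\cap\varphi^{-1}H\cap\dots\cap\varphi^{-i}H$. Then $H_1$ is the preimage of $F^1$, and $\varphi$ embeds $H_{i+1}/H_{i+2}$ in $H_i/H_{i+1}$. So these quotients have length at most $1$. The intersection of the $H_i$ is $\varphi$-stable, hence spanned by its invariants, hence equal to $N_W$. Since $H/N_W$ has length $\sigma$, we get $H_\sigma=N_W$. Dually $M_W=\sum_{i\geq0}\varphi^{-i}H$.

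Let $e_0$ generate $H_{\sigma-1}/N_W$ and put $e_i=\varphi^ie_0$. The $e_i$ span $A_N\otimes k$, so any $2\sigma$ consecutive ones form a basis. We have
$$H/N_W=\langle e_0,\dots,e_{\sigma-1}\rangle,\qquad(H+\varphi^{-1}H)/N_W=\langle e_{-1},\dots,e_{\sigma-1}\rangle.$$
The preimage of $F^2$ in $H$ is $pH_1^\vee=p(H+\varphi^{-1}H)$. So division by $p$ identifies the two kernels in (2) with the intersections of $V(L)\otimes k$ with these two spaces. If $V(L)\otimes k$ contains a non-zero vector $x$ in the span of $j$ consecutive $e_i$, then it contains the independent vectors $x,\varphi x,\dots,\varphi^{2\sigma-j}x$. Thus it meets this span non-trivially exactly when $v(L)>2\sigma-j$.

(3) The operator $f(\alpha^{-1})$ commutes with $\varphi$ and kills $H/H_1=H^2(X,\mathcal O_X)$. So it kills $e_0$, and hence $A_N$. The same holds for its adjoint $f(\alpha)$.

(4) The map $x\mapsto(x,x)\bmod W$ is additive on $M_W$ and vanishes on each $\varphi^{-i}H$. For the second assertion, let $x\in L^\vee$ with $2x\in L$. Choose $y\in(L^\perp)^\vee$ with $x+y\in M$. Then $2y\in L^\perp$ and $(x,x)+(y,y)\in\Z$.

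(5) If $F^2\subset E_k$, then $E^\perp\subset H_1$. So $E^\perp$ is $\varphi$-stable and lies in $N_W$. Hence $E^\perp=(L^\perp)_W$, and $v(L^\perp)\le\sigma$ by (2).

Let $v(L)=\sigma$. By (2), $L_W$ and $(L^\perp)_W$ are direct summands of $H$, and both reductions contain $F^2$. Write $\omega/p=x+y$ with $x\in H$ and $y\in\varphi^{-1}H$. Its class is a non-zero element of $V(L)\otimes k$. By the proof of (2), $\omega/p$ lies neither in $H$ nor in $\varphi^{-1}H$. So $x$ generates $H/H_1$ and $y$ generates $H_1^\vee/H$, and $(x,y)\in p^{-1}W^\times$. As $Q(x),Q(y)\in W$, we obtain $Q(\omega)\in pW^\times$.
\end{proof}

We call a non-zero primitive $\alpha$-stable sublattice $T\subset N$ \emph{admissible of level $d$} if it is orthogonal to an ample class and $\Phi_d(\alpha)T=0$. We write $\bar T=T/pT$.

\begin{prop}
Let $\alpha\in\Aut(X)$. In (1) and (2), let $T$ be admissible of level $d$.
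\begin{enumerate}
\item If $v(T)>\sigma$, or if $v(T)=\sigma$ and $d\ge3$, then $\alpha$ is liftable over $W[\zeta_d]$.
\item Let $v(T)=\sigma$ and $d\le2$. If a generator of $F^2$ lifts to an isotropic vector of $T\otimes O$, then $\alpha$ is liftable over $O$. If $Q\ne0$ on $\bar T$, there is such a ring $O$ of degree $2$.
\item Assume that $\alpha$ is liftable over a ring $O$ of degree at most $p-1$. Then there is an admissible $T$ with $v(T)\ge\sigma$, whose level is the order of a root of unity in $O$ lifting $\rho(\alpha)$. If $v(T)=\sigma$, then $O\ne W$ and $Q\neq0$ on $\bar T$.
\end{enumerate}
\end{prop}
\begin{proof}
For (1) and (2) we apply Proposition 2.5 to $S=T^\perp$. Its hypotheses follow from Lemma 3.2. In (2) the quadric is regular because $Q(\omega)\in pW^\times$. If $y\in T$ and $p\nmid Q(y)$, then $Q(\omega+xy)$ is an Eisenstein polynomial of degree $2$ in $x$.

For (3), let $T$ be the orthogonal complement in $N$ of the N\'eron--Severi group of the geometric generic fiber. It is admissible, and its level is the order of the eigenvalue on the $2$-form. The maximal ideal of $O$ has divided powers, so the de Rham cohomology of the lifting is $H\otimes O$. Its Hodge line is isotropic and lies in $(H\cap T_K)\otimes O$. Lemma 3.2(5) gives $v(T)\ge\sigma$, and shows that equality is impossible for $O=W$. If equality holds and $Q=0$ on $\bar T$, then $Q/p$ takes a unit value on every lift of a generator of $F^2$. This is also impossible.
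\end{proof}

Since $v(T)>\sigma$ is equivalent to $\disc T>\disc T^\perp$, parts (1) and (3) give the following.

\begin{thm}
Let $X$ be supersingular. Then $\alpha\in\Aut(X)$ is liftable over $W$ if and only if there is a primitive $\alpha$-stable sublattice $T\subset N$, orthogonal to an ample class, such that $\disc T>\disc T^\perp$ and $\Phi_d(\alpha)T=0$ for some $d$ with $\zeta_d\in W$. \qed
\end{thm}

\section{Automorphisms of finite order}

Let $\Lambda$ be the K3 lattice and $U$ the hyperbolic plane. A symplectic automorphism $u$ of finite order of a complex K3 surface has order at most $8$, and its action on $\Lambda$ depends only on the order (\cite{Ni1}). We need the following data (\cite{GS}, \cite{Ha}). Here $a^b$ stands for $(\Z/a)^b$.
$$
\begin{array}{c|cccccccc}
\text{order of }u&1&2&3&4&5&6&7&8\\ \hline
\rk\Lambda^u&22&14&10&8&6&6&4&4\\
\text{multiplicity of }-1&0&8&0&6&0&4&0&4\\
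A_{\Lambda_u}&0&2^8&3^6&2^2\,4^4&5^4&6^4&7^3&2\cdot4\cdot8^2
\end{array}
$$
For the orders $4$, $5$ and $6$, the lattice $\Lambda^u$ is respectively
$$U\oplus U(4)^2\oplus\langle-2\rangle^2,\qquad U\oplus U(5)^2,\qquad U\oplus U(6)^2.$$
In particular $\Lambda_u$ is not coeven for order $4$. The ranks in the table determine the eigenvalues of $u$, and in each case $\det(1-u\mid\Lambda_u)=\disc\Lambda_u$. So the inclusion $(1-u)\Lambda_u^\vee\subset\Lambda_u$ is an equality. We shall also use Milgram's formula: the discriminant form of an even lattice determines its signature modulo $8$.

We call a symplectic automorphism $u$ of finite order of $X$ \emph{classical} if $(N_u,u)$ is isomorphic to one of these pairs $(\Lambda_u,u)$. Then the powers of $u$ are classical, and
\begin{equation}\label{tight}
N_u=(1-u)N_u^\vee=(1-u)M.
\end{equation}

\begin{lem}
A symplectic automorphism $u$ of finite order is classical in each of the following cases.
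\begin{enumerate}
\item[(a)] $\rk N^u\ge3$ and $l(N_u)<\rk N^u$.
\item[(b)] $p=2$, $l(N_u)=\rk N^u\ge3$, and $N_u$ is not coeven.
\item[(c)] $v(N_u)<\sigma$.
\end{enumerate}
\end{lem}
\begin{proof}
The lattice $N_u$ is orthogonal to an ample class, so it is negative definite and has no roots. By Lemma 3.2(3), $u$ is trivial on $A_{N_u}$. Suppose that $N_u$ embeds primitively in $\Lambda$. Then $u$ extends by the identity on the complement. By the surjectivity of the period map and the Torelli theorem, it comes from a symplectic automorphism (\cite{Ni1}, \cite{Ha}).

Nikulin's criterion for such an embedding (\cite{Ni2}, Theorem 1.12.2) consists of the inequality $\rk N_u\le19$ and one local condition at each prime $\ell$. For $\ell\ne p$ it holds because $N\otimes\Z_\ell\simeq\Lambda\otimes\Z_\ell$. At $p$ it is automatically satisfied under (a) or (b).

In case (c), Lemma 3.2(1) gives $l(N_u)\le\rk N^u-2$. By (a) we only have to exclude $\rk N^u=2$, in which case $N_u$ is unimodular at $p$. Write $u=gu'$ with $g$ the $p$-part of $u$. The hypothesis (c) also holds for $g$, and $A_{N_g}$ is a $p$-group. There is no definite even unimodular lattice of rank $20$, so $\rk N^g\geq3$ and $g$ is classical.

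A symplectic automorphism of order prime to $p$ has the same eigenvalues as over $\mathbb C$ (\cite{DK}, Theorem 3.3 and Proposition 4.1). So $\rk N^{u'}\ge4$, and $C=(N_g\cap N^{u'})\otimes\Z_p$ is not zero. It is an orthogonal summand of both $N_u\otimes\Z_p$ and $N_g\otimes\Z_p$. The first fact gives $C=C^\vee$, and the second gives $C=(1-g)C^\vee$. This contradicts Nakayama's lemma.
\end{proof}

Fix $\alpha$ of finite order $n$. Let $n'$, $\alpha_p$ and $q$ be as in the introduction, and let $m$ be the order of $\rho(\alpha)$. By Lemma 3.2(1), $q$ is the least power of $p$ with $v(N_{\alpha_p^q})<\sigma$. We put $T_d=\ker\Phi_d(\alpha)\subset N$. If $d>1$ and $T_d\ne0$, then $T_d$ is admissible.

If $f,h\in\Z[x]$ and $h(\rho(\alpha))\ne0$, then $h(\alpha)$ is invertible on $A_N$ by Lemma 3.2(3). Therefore
\begin{equation}\label{tame}
V(\ker f(\alpha)h(\alpha))=V(\ker f(\alpha)).
\end{equation}

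\begin{lem}
We have $V(T_m)=V(N^{\alpha_p})$. If $q>1$ and $w=\alpha_p^{q/p}$, then $V(T_{mq})=V(N_w)$. In particular $v(T_{mq})\ge\sigma$, and the inequality is strict if $q=1$.
\end{lem}
\begin{proof}
The first equality is \eqref{tame} for the factor $\Phi_m$ of $x^{n'}-1$.

Let $q>1$. Then $u=w^p$ is classical by Lemma 4.1(c). Let $x\in M\cap(N_w)_\Q$. The vector $\Phi_p(w)x$ lies in $(N_u)_\Q$, and it lies in $N$ by Lemma 3.2(3). By \eqref{tight} there is $y\in M$ with
$$\Phi_p(w)x=(1-u)y=\Phi_p(w)(1-w)y.$$
So $x-(1-w)y$ is killed by $\Phi_p(w)$, and it is congruent to $x$ modulo $N$. Thus $V(N_w)=V(\ker\Phi_p(w))$. Finally $\Phi_p(w)=\prod_{c\mid n'}\Phi_{cq}(\alpha)$, and only the polynomial with $c=m$ vanishes at $\rho(\alpha)$. We conclude by \eqref{tame}.
\end{proof}

Proposition 3.3(1) now applies unless $mq=1$, or $mq=2$ and $v(T_2)=\sigma$. For these two cases we need admissible sublattices of $T_1=N^\alpha$. Multiplication by $p$ identifies $V(T_1)$ with a subspace $\bar V$ of the radical of $\bar T_1$. We have $Q=0$ on $\bar V$. For $p=2$ this follows from Lemma 3.2(4).

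\begin{lem}
Every non-zero hyperplane of $\bar T_1$ is the reduction $\bar T$ of an admissible lattice $T$ of level $1$, and $v(T)=\dim(\bar T\cap\bar V)$.
\end{lem}
\begin{proof}
Let $x\in T_1^\vee$ define the hyperplane, and let $\lambda\in T_1$ be ample. For $c\gg0$ the rational class $x+pc\lambda$ is ample. We take for $T$ its orthogonal complement in $T_1$. Then $V(T)\simeq(T\cap pM)/pT=\bar T\cap\bar V$.
\end{proof}

\begin{lem}
Let $p=2$. Let $T$ be admissible of level at most $2$, with $v(T)=\sigma$ and $Q\ne0$ on $\bar T$.
\begin{enumerate}
\item[(a)] If the bilinear form on $\bar T$ is not zero, $\alpha$ is liftable over $W[\zeta_4]$.
\item[(b)] If $A_T$ has no element of order $4$, $\alpha$ is liftable over $W[\zeta_4]$.
\item[(c)] If $\rk T=4$ and $A_T=2\cdot4\cdot8^2$, $\alpha$ is liftable over $W[\zeta_8]$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $O$ be the ring in question, with uniformizer $\pi$, and put $i=\zeta_4$. By Proposition 3.3(2), we must lift a generator of $F^2$ to an isotropic vector of $T\otimes O$. Every unit of $\Z_2$ is a square in $O$.

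(a) The lattice $T_W$ contains a hyperbolic pair $e,f$. By Lemma 3.2(5) we can choose the lift $\omega\in T_W$ orthogonal to it. Take $\omega+\pi e-\pi^{-1}Q(\omega)f$.

(b) By (a), we may assume that $T(1/2)\otimes\Z_2$ is odd and unimodular. So $Q=\sum X_j^2$ over $O$. Let $a_j\in W$ lift the coordinates of the generator. Then $\sum a_j^2\in2W$. If all $a_j$ are congruent modulo $2$, their number is even, and we take $(a_1,ia_1,\dots,a_1,ia_1)$. Otherwise let $a_1\not\equiv a_2$. The value of $Q$ at $(a_1+\pi y+\pi z,\ a_2+i\pi z,\ a_3,\dots)$ is
$$\textstyle\sum a_j^2+\pi^2y^2+2\pi a_1y+2\pi(a_1+ia_2+\pi y)z.$$
Choose $y$ with $\sum a_j^2+\pi^2y^2\in2\pi O$, and solve for $z$.

(c) A Jordan decomposition gives $Q=X_0^2-2X_1^2+4z(x)^2+8G(x)$ over $O$. Here $x=(X_2,X_3)$, $G$ is a quadratic form, and $z$ is a linear form which is zero or primitive. By Lemma 3.2(5) the generator has the form $(0,1,a)$. Put $X_1=1$ and $X_0=\sqrt2+2y$. We have to solve
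$$y^2+\sqrt2\,y+z(x)^2+2G(x)=0,\qquad x\equiv a\pmod\pi.$$
If $z=0$, the substitution $y=\sqrt2\,y'$ gives $y'^2+y'+G(x)=0$. Otherwise put $y=z(x)+\pi y'$ and divide by $\sqrt2$. Modulo $\pi$ this gives $z(x)+cy'^2=0$ with $c\neq0$. Hensel's lemma applies in both cases.
\end{proof}

\begin{prop}
Let $p=2$ and let $\alpha$ be exceptional. Then $\alpha$ is liftable over a ring of degree $2$. It is liftable over $W[\zeta_4]$ if $n\ne8$, and over $W[\zeta_8]$ if $n=8$.
\end{prop}
\begin{proof}
By Proposition 3.3(2), it suffices to find a lattice as in Lemma 4.4, with case (c) used only for $n=8$. Here $\alpha$ is symplectic, and $v(T_1)=v(T_2)=\sigma$ by Lemma 4.2. Put $u=\alpha^2$. By \eqref{tame}, $v(N_u)<\sigma$. So $u$ is classical and $l(N_u)\le\rk N^u-2$, which excludes order $8$ for $u$. Let $r_j=\rk T_j$, so that $r_1+r_2=\rk N^u$.

\emph{Case 1: $u$ has odd order.} Then $N_u\otimes\Z_2$ is a unimodular orthogonal summand of $N\otimes\Z_2$. By Lemma 3.2, $l(T_1)=l(T_2)$, and $T_1$ is coeven if and only if $T_2$ is. Since $(1\pm\alpha)M\subset N$, neither discriminant group has an element of order $4$. If $Q\neq0$ on $\bar T_2$, we apply Lemma 4.4(b) to $T_2$.

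Otherwise $T_2(1/2)\otimes\Z_2$ is even and unimodular, so $r_2$ is even. Moreover $T_1\otimes\Z_2=C_0\oplus C_1(2)$, with $C_0,C_1$ even unimodular and $\rk C_1=r_2$.

Suppose $C_0=0$. Then $4\mid\rk N^u$, so $u$ has order $7$. The lattice $(T_1\oplus T_2)(1/2)$ is even, of signature $(1,3)$ and of odd discriminant. Since $2$ is a square modulo $7$, it has the same discriminant form as $\Lambda^u$, whose signature is $(3,1)$. This contradicts Milgram's formula.

So there is $x_0\in C_0$ with $Q(x_0)$ odd. The hyperplane $x_0^\perp\subset\bar T_1$ contains $x_0$ and $\bar V$. Let $T$ be given by Lemma 4.3. If $\rk C_0\ge4$, Lemma 4.4(a) applies. Let $\rk C_0=2$. Then the bilinear form on $\bar T$ is zero and $\rk T=r_2+1$. Over $\Z_2$, the lattice $T$ is the complement in $T_1$ of a vector $x\in x_0+2T_1^\vee\subset T_1$, and $Q(x)$ is odd. So the $2$-part of $\disc T$ is $2^{r_2+1}$, and Lemma 4.4(b) applies.

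\emph{Case 2: $u$ has order $2$, $4$ or $6$.} For $g\in\{\alpha,-\alpha,u\}$, the group $N_g^\vee/(1+g)N_g^\vee$ is torsion free. Indeed, a torsion element is represented by some $x\in N_g^\vee\cap(N_{g^2})_\Q$. Since $g$ is trivial on $A_N$, we have $(1-g)x\in N_{g^2}$. By \eqref{tight}, $(1-g)x=(1-g^2)y$ with $y\in N_g^\vee$. Hence $x=(1+g)y$.

Let $g=\pm\alpha$. Then $A_{N_g}/2A_{N_g}$ is a quotient of this free group, whose rank is $\rk N^{-g}$. By Lemma 3.2(1),
$$l(T_1)\le r_2,\qquad l(T_2)\le r_1.$$
Further, Lemma 3.2(1) and \eqref{tight} give
\begin{equation}\label{twice}
2A_{N^g}\simeq2A_{N_g}=(1+g)A_{N_g}\simeq(1+g)N_u^\vee/N_u\simeq N_u^\vee/(1-g)N_u^\vee.
\end{equation}
The group $N_u^\vee/(1+u)N_u^\vee$ is a free $\Z[i]$-module, on which $g$ acts as $i$. By the table its rank is $\mu=4,3,2$ for $u$ of order $2,4,6$. Since $1+u$ lies in the ideal $(2,1-g)$, the $2$-part of \eqref{twice} needs exactly $\mu$ generators.

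If the bilinear form on $\bar T_2$ is not zero, we apply Lemma 4.4(a). So let $r_2=l(T_2)\le r_1$. Then $r_1\ge3$. Suppose that $T_1(1/2)$ is an even lattice. Then $r_1=l(T_1)\le r_2$, so $r_1=7,4,3$ respectively. The discriminant group of $T_1(1/2)$ is $2A_{T_1}$, so its form modulo $2$ is alternating of rank $r_1-\mu$. This number is odd, a contradiction.

Hence $l(T_1)<r_1$ or $T_1$ is not coeven. By Lemmas 3.2 and 4.1, $\alpha$ is classical, and $n=4$ or $8$.

Let $n=4$. Then $r_1=8$, $l(T_1)=6$ and $T_1$ is not coeven. So $\bar V$ is strictly smaller than the radical of $\bar T_1$. Choose a hyperplane which contains $\bar V$ but not the radical. Lemmas 4.3 and 4.4(a) apply to it.

Let $n=8$. Then $r_2=l(T_2)=4$. By \eqref{twice}, $2A_{T_2}$ has three generators and order $\det(1+\alpha\mid N_u)=2^5$. It is a quotient of $A_{N_u}$, so it is killed by $4$. Therefore $A_{T_2}=2\cdot4\cdot8^2$, and Lemma 4.4(c) applies.
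\end{proof}

\begin{thm}
Let $\alpha$ be an automorphism of finite order $n$ of a K3 surface $X/k$.
\begin{enumerate}
\item The least degree of a ring over which $\alpha$ is liftable is $\phi(q)$ if $\alpha$ is not exceptional, and $2$ if $\alpha$ is exceptional.
\item $\alpha$ is liftable over $W[\zeta_q]$, unless $p=2$ and $\alpha$ is exceptional. In that case it is liftable over $W[\zeta_4]$ if $n\neq8$, and over $W[\zeta_8]$ if $n=8$.
\item If $X$ has finite height or $q\notin\{p,4\}$, then $\alpha$ is liftable over $O$ if and only if $\zeta_q\in O$.
\end{enumerate}
\end{thm}
\begin{proof}
By Theorem 3.1 we may assume that $X$ is supersingular.

We begin with (2). Let $mq>1$. By Lemma 4.2 and Proposition 3.3(1), $\alpha$ is liftable over $W[\zeta_{mq}]=W[\zeta_q]$, unless $m=1$, $q=2$ and $v(N_{\alpha_p})=\sigma$. This is the exceptional case for $p=2$, treated in Proposition 4.5.

Let $mq=1$. Then $v(T_1)>\sigma$, so $\alpha$ is classical. Lemma 4.3 provides an admissible $T$ with $v(T)>\sigma$, unless $\bar V=\bar T_1$ and $v(T_1)=\sigma+1$. In that case $T_1(1/p)$ is an even lattice and $l(N_\alpha)=\rk T_1-2$. By the table,
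$$(n,p)\in\{(4,2),\ (5,5),\ (6,2),\ (6,3)\}.$$
In the first case $T_1$ is coeven and $N_\alpha$ is not, contrary to Lemma 3.2(4). In the other cases the discriminant group $pA_{T_1}\simeq pA_{N_\alpha}$ of $T_1(1/p)$ has order prime to $p$. Away from $p$, the lattices $T_1$ and $\Lambda^\alpha$ have the same discriminant form. So the discriminant form of $T_1(1/p)$ is that of $U(n/p)^2$. Its signature is $(1,5)$, contrary to Milgram's formula. This proves (2).

Next we prove (3). We may assume $q>p$ and $q\ne4$. Suppose that $\alpha$ lifts over a ring not containing $\zeta_q$. Put $g=\alpha_p$, $s=q/p$ and $w=g^s$. The lifting of $w$ is symplectic, so $N_w$ contains $\Lambda_w$ with finite index. The order of $w$ is not $8$. Otherwise $g$ would act on the rank $8$ lattice $N_{w^4}$ with eigenvalues of order $8s\ge32$. The table now gives $l(N_w)\le l(\Lambda_w)<\rk N^w$. So $w$ is classical by Lemma 4.1(a).

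Put $\nu=1+g+\dots+g^{s-1}$, and let $*$ denote the adjoint. Let $x,x'\in M\cap(N_w)_\Q$. By \eqref{tight}, $(1-g)x\in N_w=(1-g)\nu N_w^\vee$. So $x=\nu y$ with $y\in N_w^\vee$. Lemma 3.2(3) gives $\nu^*x'\in N_w$, and hence $(x,x')=(y,\nu^*x')\in\Z$. If $p=2$, write $\nu=(1+g^{s/2})\nu_1$. Since $s/2$ is even, $\nu_1^*x\in N_w$, and
$$(x,x)=2(\nu_1y,x)=2(y,\nu_1^*x)\in2\Z.$$
So $V(N_w)$ defines an even overlattice of $N$. It is unimodular, because $v(N_w)\ge\sigma$. This is impossible in signature $(1,21)$, and (3) follows.

It remains to prove (1) for $q\in\{p,4\}$. Let $p=2$. If $q=4$, then $T_m$ and $T_{2m}$ lie in $N^{\alpha_p^2}$, so $v(T_m),v(T_{2m})\le\sigma$. The same inequalities hold if $\alpha$ is exceptional. In both cases $\alpha$ is not liftable over $W$, by Proposition 3.3(3). Together with (2) and Proposition 4.5, this settles $p=2$.

Let $q=p$ be odd. Then $v(T_m)=v(N^{\alpha_p})\le\sigma$, so again $\alpha$ is not liftable over $W$. Suppose it lifts over a ring of degree less than $p-1$. Proposition 3.3(3) gives an admissible $T\subset T_m$ with $v(T)=v(T_m)=\sigma$ and $Q\neq0$ on $\bar T$. By Proposition 3.3(1), $m\le2$. If $m=1$, then $\bar V\subsetneq\bar T\subsetneq\bar T_1$, so $\rk T_1\ge\sigma+2$. Thus $\alpha$ is exceptional.

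Conversely, let $\alpha$ be exceptional. If $m=2$, take $T=T_2$. If $m=1$, apply Lemma 4.3 to a hyperplane containing $\bar V$ and a vector with $Q\ne0$. Proposition 3.3(2) gives a lifting over a ring of degree $2$.
\end{proof}

\begin{cor}
An automorphism of order $n$ is liftable over $W[\zeta_{2n}]$. It fails to be liftable over $W[\zeta_n]$ exactly when $p=2$, $n\equiv2\pmod 4$ and it is exceptional. If $p\nmid n$, it is liftable over $W$.
\end{cor}
\begin{proof}
This follows from Theorem 4.6, because $q\mid n$, and because $W[\zeta_n]=W$ when $p=2$ and $4\nmid n$.
\end{proof}

\section{Non-liftable automorphisms}

\begin{ex}
Let $p=2$ and $\sigma=6$. Let $\mathcal N$ be the Nikulin lattice, the even overlattice of $A_1^8$ obtained by adding the half sum of the eight roots. Comparing invariants (\cite{RS}), we have $N\simeq U\oplus\mathcal N\oplus D_4^3$. So $X$ has a genus one fibration with a zero section $P_0$, reducible fibers $8\tilde A_1+3\tilde D_4$, and a section $P_1$ of order $2$ disjoint from $P_0$. Let $f$ be the fiber class and let $\alpha$ be the translation by $P_1$.

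The involution $\alpha$ is trivial on $D_4^3$. It exchanges $P_0$ and $P_1$, and it exchanges the two components of each $\tilde A_1$. The invariant vectors of $(U\oplus\mathcal N)_\Q$ are therefore the vectors $af+b(P_0+P_1)$. Pairing with $P_0$ and with a component of an $\tilde A_1$, we see that such a vector lies in $M$ only if $a,b\in\Z$. So $V(N^\alpha)=A_{D_4^3}$ has dimension $6=\sigma$, and $\alpha$ is exceptional. It is liftable over $W[\zeta_4]$ but not over $W[\zeta_2]=W$.
\end{ex}

\begin{thm}
For every odd $p$, some supersingular K3 surface over $k$ has an automorphism of zero entropy which is not liftable over any $O$.
\end{thm}
\begin{proof}
If $p\ge5$, put $\ell=3$ and take the Hesse pencil $x^3+y^3+z^3=txyz$. It has four fibers $I_3$ and torsion group $(\Z/3)^2$. If $p=3$, put $\ell=5$ and take $y^2+(1-t)xy-ty=x^3-tx^2$. It has fibers $I_5,I_5,I_1,I_1$ and torsion group $\Z/5$. In both cases the fiber at infinity is $I_\ell$, so the Hasse invariant $h(t)$ has degree exactly $p-1$.

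The base change $t=s^2+a$ gives a semistable elliptic K3 surface $Y$ with six or seven singular fibers. The root lattice $L$ of its fibers has rank $18$ or $17$, and its discriminant is prime to $p$. Frobenius acts on $H^2(Y,\mathcal O_Y)$ through the coefficient of $s^{p-1}$ in $h(s^2+a)$. This is a polynomial in $a$ of degree $(p-1)/2$, since $p\nmid\binom{p-1}{(p-1)/2}$. We take for $a$ one of its roots. Then $Y$ has height at least $2$ and Picard number at least $19$, so it is supersingular.

We claim that some section $P$ generates the component group of every fiber. Let $\tilde L$ be the primitive closure of $L$. Since $p\nmid\disc\tilde L$, the map $NS(Y)\to\tilde L^\vee$ is surjective. So the image of the Mordell--Weil group in $A_L$, the product of the component groups, is the annihilator of the torsion group $\tilde L/L$.

By the height formula, a section of order $2$ would require a non-empty set of fibers $I_b$, with $b$ even, such that $8\mid\sum b$. The even indices present are $(6)$, $(6,6)$, $(10)$, $(10,2)$ or $(10,10)$, so there is no such section. Hence the torsion group is $(\Z/3)^2$ for $\ell=3$. For $\ell=5$ it is cyclic, because there is a fiber $I_1$, so it is $\Z/5$. Each fiber $I_b$ with $\ell\mid b$ defines a non-zero character $\chi_j$ of the torsion group, and we need a relation $\sum c_j\chi_j=0$ with all $c_j\in\F_\ell^\times$. For $\ell=5$ it exists because there are at least two such fibers. For $\ell=3$, two of the four singular fibers are not branched, and they contribute $\chi,\chi,\chi',\chi'$ with $\chi,\chi'$ independent. Every element of $\F_3$ is a sum of two non-zero elements, so the relation exists. This proves the claim. The Mordell--Weil rank is positive, so we may take $P$ of infinite order.

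The Tate--Shafarevich group of the fibration is $\operatorname{Br}(Y)$, a non-zero $p$-primary group (\cite{Ar}; \cite{Hu}, Chapter 11). Let $X$ be a non-trivial torsor. It is a supersingular K3 surface with the same fibers, and all its multisections have degree divisible by $p$. If $f$ is the fiber class, $f/p$ is thus a non-zero isotropic element of $A_N$. As $N$ has no even unimodular overlattice, $\sigma\ge2$.

Let $\alpha$ be the translation by $P$ on $X$. It is symplectic and of infinite order, so it has infinite order on $N$. It permutes the components of each fiber transitively, and it is trivial on $\operatorname{Pic}^0$ of the generic fiber. Hence its eigenvalues on $N$ have order dividing $2\ell$, and $1$ has multiplicity $22-\rk L\le5$. It has finite order on the subquotient $L_\Q$, so it has a non-trivial Jordan block for the eigenvalue $1$.

Suppose that $\alpha$ lifts. The eigenvalue on the lifted $2$-form has order prime to $p$ and reduces to $1$, so it equals $1$. Thus $\alpha$ is trivial on the transcendental lattice of the geometric generic fiber. The generalized $1$-eigenspace in the N\'eron--Severi group of that fiber is non-degenerate and carries a non-trivial unipotent isometry. So it has dimension at least $3$. Therefore the transcendental lattice has rank $2$, and the N\'eron--Severi group contains $U\oplus E_8^2$ (\cite{SI}). It follows that $N=U\oplus E_8^2\oplus C$ with $C$ definite of rank $4$. Since $\sigma\ge2$, the lattice $C(1/p)$ is even and unimodular. This is impossible.
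\end{proof}

\end{document}
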